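\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{proposition}{Proposition}

\newcommand{\defeq}{:=}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\fro}[1]{\lVert#1\rVert_{\mathrm F}}
\newcommand{\inprod}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\ma}{\mathbf{A}}
\newcommand{\mb}{\mathbf{B}}
\newcommand{\mc}{\mathbf{C}}
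\newcommand{\me}{\mathbf{E}}
\newcommand{\mf}{\mathbf{F}}
\newcommand{\mg}{\mathbf{G}}
\newcommand{\mh}{\mathbf{H}}
\newcommand{\id}{\mathbf{I}}
\newcommand{\mk}{\mathbf{K}}
\newcommand{\mm}{\mathbf{M}}
\newcommand{\mpk}{\mathbf{P}}
\newcommand{\mq}{\mathbf{Q}}
\newcommand{\mr}{\mathbf{R}}
\newcommand{\ms}{\mathbf{S}}
\newcommand{\mmu}{\mathbf{U}}
\newcommand{\mv}{\mathbf{V}}
\newcommand{\mw}{\mathbf{W}}
\newcommand{\mx}{\mathbf{X}}
\newcommand{\my}{\mathbf{Y}}
\newcommand{\mz}{\mathbf{Z}}
\newcommand{\mpi}{\boldsymbol{\Pi}}
\newcommand{\mzero}{\mathbf{0}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Cover}{\mathsf{Cover}}

\title{Mixed Packing-Covering SDPs and Optimal Diagonal Scaling\\ in Least-Squares Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding the best row scaling of a matrix is a mixed packing-covering semidefinite program (MPC SDP). Nearly-linear time width-independent solvers are known for pure packing SDPs, but extending them to matrix covering constraints has been an open problem.

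We show that an MPC SDP can be $(1+\eps)$-approximated in essentially the time of one least squares solve. Suppose the program has $n$ variables, and its $d\times d$ constraint matrices are given by factors with $N$ nonzero entries in total. For every fixed $\delta>0$, our algorithm runs in time $\tO(N+nd+d^{\omega+\delta})$, where $\omega$ is the matrix multiplication exponent. The runtime has no dependence on the width. In particular, a near-optimal row scaling of an $n\times d$ matrix can be computed in time $\tO(nd+d^{\omega+\delta})$ regardless of the optimal condition number. This is nearly linear for tall dense matrices.

The main tool is a pair of online learners which simulate matrix multiplicative weights, against adaptively chosen rank-one updates from a fixed dictionary, in amortized time $\tO(d^{\omega-1+\delta})$ per update.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
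\newpage

\section{Introduction}\label{sec:intro}

Rescaling rows or columns is the cheapest way to improve the condition number of a matrix, and the search for the best rescaling is a classical problem \cite{FS55,Slu69}. Jambulapati, Li, Musco, Sidford and Tian \cite{JLMST21} showed that a near-optimal scaling of $\ma$ can be found in time $\tO(\nnz(\ma)\cdot(\kappa^\star)^{1.5})$, where $\kappa^\star$ is the condition number after optimal scaling. The bound is nearly linear only when $\kappa^\star$ is small.

They traced the overhead to a gap in the theory of positive semidefinite programming. Optimal scaling imposes both an upper and a lower spectral bound, so it is a mixed packing-covering SDP, and $\kappa^\star$ is its \emph{width}. Mixed linear programs \cite{You01} and pure packing SDPs \cite{JY11,PTZ16,ALO16} have fast solvers whose cost is essentially independent of the width. A solver for the mixed semidefinite case was announced in \cite{JLLPT20}, but its analysis had an error. The problem is posed as open in \cite{JLMSST23}, even for pure covering, and is still recorded as open in \cite{Ovs26}. In this paper we give a width-independent solver for the general mixed problem whose total cost is essentially that of least squares regression.

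\subsection{Problem statement}

\noindent\textbf{Mixed packing-covering SDPs.} The input consists of $d\times d$ positive semidefinite matrices
\[
\mpk_i=\mmu_i\mmu_i^\top\neq\mzero,\qquad \mc_i=\mv_i\mv_i^\top,\qquad i\in[n].
\]
As in \cite{PTZ16,JLMSST23}, they are given by their factors, which may have any number of columns. Let $N\defeq\sum_i(\nnz(\mmu_i)+\nnz(\mv_i))$. Writing $\mpk(w)\defeq\sum_iw_i\mpk_i$ and $\mc(w)\defeq\sum_iw_i\mc_i$, the goal is to approximate
\begin{equation}\label{eq:opt}
\opt\defeq\max\left\{\lmin(\mc(w))\;:\;w\in\R^n_{\ge0},\ \mpk(w)\preceq\id\right\}.
\end{equation}
If the packing and covering matrices have different dimensions, we pad the packing matrices with zeros, or add diagonal copies of the $(1,1)$ entry to the covering matrices. The feasibility problem of \cite{JLMST21} asks whether $\opt\ge1$. Its width is $\max_i\lmax(\mc_i)/\lmax(\mpk_i)$.

\medskip\noindent\textbf{Diagonal scaling.} Let $\kappa(\cdot)\defeq\lmax(\cdot)/\lmin(\cdot)$. For full-rank $\ma\in\R^{n\times d}$ with $n\ge d$, and positive definite $\mk$, the inner and outer scaling problems of \cite{JLMST21} ask for nonnegative diagonal $\mw$ nearly attaining
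\[
\kappa_i^\star(\ma)\defeq\min_{\mw}\kappa(\ma^\top\mw\ma)\qquad\text{and}\qquad\kappa_o^\star(\mk)\defeq\min_{\mw}\kappa(\mw^{1/2}\mk\mw^{1/2}).
\]

\subsection{Our contributions}

Throughout, $\omega\ge2$ is any constant such that $d\times d$ matrices can be multiplied in $O(d^\omega)$ operations. By \cite{Ope26}, any $\omega>9/4$ will do. The notation $\tO$ hides factors polynomial in $1/\eps$, $\log(Nd)$ and the logarithm of the inverse failure probability. The degree of the polynomial may depend on the constant $\delta$ below.

\begin{theorem}[informal, see Theorem~\ref{thm:main}]\label{thm:intro}
For every fixed $\delta>0$, a randomized algorithm finds $w\in\R^n_{\ge0}$ with $\mpk(w)\preceq\id$ and $\lmin(\mc(w))\ge(1-\eps)\opt$ in time
\[
\tO\left(N+nd+d^{\omega+\delta}\right).
\]
\end{theorem}

The number of arithmetic operations does not depend on the width, even logarithmically. For dense factors we have $nd=O(N)$. The bound is then the input size plus $d^{\omega+\delta}$, which matches the best known cost of least squares regression \cite{NN13} up to the factor $d^\delta$. Least squares is a natural benchmark, since estimating $\opt$ includes estimating a regression residual (Section~\ref{sec:apps}).

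Theorem~\ref{thm:intro} removes the dependence on $\kappa^\star$ from the scaling problems.

\begin{theorem}[informal, see Corollary~\ref{cor:scaling}]\label{thm:introscaling}
For every fixed $\delta>0$, a diagonal $\mw$ with $\kappa(\ma^\top\mw\ma)\le(1+\eps)\kappa_i^\star(\ma)$ can be computed in time $\tO(nd+d^{\omega+\delta})$. A $(1+\eps)$-optimal outer scaling of an explicit $d\times d$ matrix can be computed in time $\tO(d^{\omega+\delta})$.
\end{theorem}

For dense $\ma$ with $n\ge d^{1.26}$, the first bound is nearly linear in the input size. It is then smaller than even the bound $\tO(\nnz(\ma)\sqrt{\kappa^\star})$ which \cite{JLMST21} derive from a conjectured subroutine. We obtain the same runtime for $E$-optimal experimental design, and for the average-case scaling problem which \cite{JLMST21} solve only conditionally.

Our solver has three limitations. It is sequential, with $\tO(d)$ rounds, so it does not give the polylogarithmic iteration count conjectured in \cite[Assumption~1]{JLMST21}. It is not nearly linear on very sparse inputs, where width-dependent methods can be faster if the width is small. Finally, we count exact arithmetic operations and do not bound bit complexity.

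\subsection{Our techniques}

We solve \eqref{eq:opt} as a game lasting $T=\tO(d)$ rounds. In each round, two learners announce positive semidefinite matrices $\my_t$ and $\mz_t$, which assign a reward to covering and a price to packing. A third player picks a constraint, and one random rank-one piece of it is added to each side. A normalization step (Section~\ref{sec:normalize}) chooses the step sizes so that $\tO(d)$ rounds suffice at every width. Implemented directly, a round costs $d^2$ for the matrix updates and $N$ for scanning the constraints. We need to save polynomial factors in both.

\medskip\noindent\textbf{Covering.} A covering solution may need eigenvalues far above the target, and these cannot be forbidden. We discount them by replacing $\mc$ with $\mc(\id+\mc/\gamma)^{-1}$ for a threshold $\gamma$. The inner product of this matrix with a density matrix is the value of a ridge regression problem, so each step of matrix multiplicative weights becomes an online regression problem. We then use the fact that $k$ rounds involve only $k$ vectors from a fixed dictionary. By a union bound, a Gaussian sketch of dimension $\tO(k)$ preserves the ridge value of \emph{every} such sequence, however adaptively it is chosen. The sketched problem is again a ridge regression, so we can recurse. A level with blocks of length $k$ spends $\tO(dk^{\omega-1+\delta})$ time per block, for a total of $\tO(d^{\omega+\delta})$.

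The rewards at the bottom of the recursion are not accurate estimates of any true gradient, and we never claim that they are. We prove only two one-sided statements. Reward that is collected corresponds to real coverage, and the average trace of $\my_t$ is nearly $1$ or more.

\medskip\noindent\textbf{Packing.} Multiplicative weights can be updated once per block if each block has small spectral norm. We enforce this with a second copy of multiplicative weights, run in a sketch of the block. A sketch of dimension about $k$ inflates traces by a factor $d/k$, so its prices are scaled down by $\eps k/d$. The block is closed as soon as the unscaled prices paid reach $1$. We recurse a constant number of times.

\medskip\noindent\textbf{Choosing constraints.} Both learners output explicit matrices of polylogarithmic rank. The third player never computes the rewards and prices of all constraints. It receives Poisson counts with these values as means, generated by a tree of sketches. The normalization bounds the total price, and the player's own regret bound then bounds the total reward. As a result, each constraint is touched $\tO(1)$ times on average over the whole game.

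\subsection{Related work}

The closest works are \cite{JLMST21} and its successor \cite{JLMSST23}. Building on \cite{LS17}, they combine matrix multiplicative weights with a packing oracle. They treat the case where $\mc_i$ is a multiple of $\mpk_i$, in time polynomial in the width.

\medskip\noindent\textbf{Positive semidefinite programming.} Jain and Yao \cite{JY12} handle matrix packing constraints together with diagonal covering constraints. Elbassioni and Makino \cite{EM18} give width-independent algorithms for pure packing and pure covering SDPs. These take $\tO(d)$ iterations, each of which works with a full $d\times d$ inverse and optimizes over all constraints. We use a similar number of rounds, handle both kinds of constraint together, and make the rounds much cheaper.

\medskip\noindent\textbf{High-accuracy solvers.} Interior point methods depend polylogarithmically on $1/\eps$, but have larger polynomial costs. For $\Theta(d)$ rank-one constraints, the textbook method takes $\tO(d^{\omega+1/2})$ time. For $\Theta(d)$ dense constraints, the best bound is $d^{13/4+o(1)}$ \cite{SZ26}. For linear programs, $\tO(nd+d^{2.5})$ time is known in the tall case \cite{BLL21}, and matrix multiplication time in the square case \cite{LP26}. Theorem~\ref{thm:intro} is a bound of this type for positive SDPs at constant accuracy.

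\medskip\noindent\textbf{Tools from earlier work.} Games with sampled feedback appear in \cite{GK95,CHW12,KY14}. Our sampler is a Poisson version of the tree sampler of \cite{BLL21}, and its treatment of adaptive queries is the same as in \cite{SZ26}. Low-rank sketches of multiplicative weights were studied in \cite{CDST19}. The chain rule for ridge values is standard in online regression \cite{AW01}, and the union bound over supports is the usual proof of the restricted isometry property \cite{BDDW08}. Sketches are used for dynamic regression in \cite{JPW23} and in multilevel solvers in \cite{DMY24}. Our normalization follows the pattern of parallel packing algorithms \cite{You01,PTZ16}. To our knowledge, the learners of Sections~\ref{sec:cover} and~\ref{sec:pack} are new.

\section{Preliminaries}\label{sec:prelims}

\paragraph{General notation.} We fix $\delta>0$ and set $L\defeq\lceil1/\delta\rceil$. Constants in $O(\cdot)$ may depend on $L$, and we assume that $\eps$ is smaller than a constant depending on $L$. We set $\theta\defeq\ln(4Nd/\eps)$. An event holds \emph{with high probability} if it fails with probability at most $e^{-C\theta}$, where the constant $C$ can be made as large as we wish by adjusting other constants. We take union bounds over $e^{O(\theta)}$ such events without comment. Arithmetic operations, comparisons, square roots, and uniform and Gaussian samples have unit cost.

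\paragraph{Matrices.} Matrices are bold, $\norm{\cdot}$ is the Euclidean or operator norm, and $\inprod{\ma}{\mb}\defeq\Tr(\ma^\top\mb)$. We write $\my\propto\exp(\mx)$ for $\my=\exp(\mx)/\Tr\exp(\mx)$. A \emph{sketch} with $m$ rows is a matrix of independent $\mathcal N(0,1/m)$ entries. Inverses and Cholesky factors of $m\times m$ positive definite matrices take $\tO(m^\omega)$ time. We discard all zero columns of the input factors.

\paragraph{Technical facts.} We use five standard results. Short proofs of the last three are in Appendix~\ref{app:deferred}.

\begin{fact}[Gaussian sketches, see \cite{Ver18}]\label{fact:jl}
There is a constant $c_0>0$ such that the following hold for $\xi\in(0,\frac12]$ and a sketch $\mpi$ with $m$ rows. For a fixed matrix $\mf$, we have $\fro{\mpi\mf}^2\in(1\pm\xi)\fro{\mf}^2$ except with probability $2e^{-c_0\xi^2m}$. For a fixed subspace of dimension $k$, all of its vectors $x$ satisfy $\norm{\mpi x}^2\in(1\pm\xi)\norm x^2$ except with probability $2\cdot9^ke^{-c_0\xi^2m}$.
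\end{fact}

\begin{fact}[Spectral approximation \cite{NN13}]\label{fact:ose}
Given $\ma$ with $d$ columns, in time $\tO(\nnz(\ma)+d^\omega)$ we can compute $\ms$ such that $(1-\eps)\ma^\top\ma\preceq\ms\preceq\ma^\top\ma$ with high probability.
\end{fact}

\begin{fact}[Matrix multiplicative weights \cite{AK16}]\label{fact:mmw}
Let $\mzero\preceq\mg_1,\dots,\mg_J\preceq A\id$ have dimension $m$, let $\xi\in(0,1]$, and let $\my_e^\pm\propto\exp(\pm\frac\xi A\sum_{e'<e}\mg_{e'})$. Then
\[
\lmax\Big(\sum_e\mg_e\Big)\le(1+\xi)\sum_e\inprod{\my_e^+}{\mg_e}+\frac{A\ln m}\xi,\qquad
\lmin\Big(\sum_e\mg_e\Big)\ge(1-\xi)\sum_e\inprod{\my_e^-}{\mg_e}-\frac{A\ln m}\xi.
\]
\end{fact}

\begin{fact}[Adapted Chernoff bound \cite{Tro11}]\label{fact:chernoff}
Let $\mzero\preceq\mx_t\preceq A\id$ be a finite adapted sequence of dimension at most $d$, and let $\overline\mx_t$ be the expectation of $\mx_t$ given the past. With high probability,
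\[
(1-\eps)\sum_t\overline\mx_t-O(A\theta/\eps)\id\preceq\sum_t\mx_t\preceq(1+\eps)\sum_t\overline\mx_t+O(A\theta/\eps)\id.
\]
\end{fact}

\begin{fact}[Factored exponential]\label{fact:exp}
Let $\mx$ be symmetric and $m\times m$ with $\norm\mx\le e^{O(\theta)}$, and let $\my\propto\exp(\mx)$. In time $\tO(m^\omega)$ we can compute a square matrix $\mb$ with $\fro\mb=1$ and $(1-\eps)\my\preceq\mb^\top\mb\preceq(1+\eps)\my$.
\end{fact}

\section{Normalizing the constraints}\label{sec:normalize}

In this section we choose a step size $1/\ell_i$ for each constraint. A single step should be small on both the packing and the covering side, yet every feasible solution should consist of only $\tO(d)$ steps. Let $c_i\defeq d+\nnz(\mmu_i)+\nnz(\mv_i)$ and $c\defeq\sum_ic_i=N+nd$. We write $v\in\mv_i$ when $v$ is a column of $\mv_i$.

\begin{lemma}\label{lem:normalize}
In time $\tO(N+d^\omega)$ we can compute $w^0,\ell\in\R^n_{>0}$, a number $\tau_v>0$ for each column $v$ of each $\mv_i$, and $D$ with $d\le D=O(d\theta^3)$, such that the following hold with high probability. Here $\mh\defeq\id+\mc(w^0)$.
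\begin{enumerate}[(a)]
\item $\mpk(w^0)\preceq\id$.
\item $\Tr\mpk_i\le\ell_i$ and $\sum_{v\in\mv_i}\tau_v\le\ell_i$ for all $i$, and $v^\top\mh^{-1}v\le\tau_v$ for all $v$.
\item $\sum_i c_i\mpk_i/\ell_i\preceq(c/d)\id$.
\item $\sum_i\ell_iw_i\le D$ for every $w\in\R^n_{\ge0}$ with $\mpk(w)\preceq\id$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta\defeq1/(4\ln2d)$, $S\defeq\lceil\log_{1+\eta}(4nd)\rceil+1$ and $\Lambda\defeq40\eta S$. Start with $w_i^{(1)}\defeq1/(4n\Tr\mpk_i)$ and with all indices active. In phase $s=1,\dots,S$, let $\my_s\propto\exp(\mpk(w^{(s)}-w^{(1)})/\eta)$. For each active $i$ and each $v\in\mv_i$, compute estimates
\[
g_i\in[1,2]\cdot\inprod{\mpk_i}{\my_s},\qquad\tau_v\in[1,4]\cdot v^\top\big(\id+\mc(w^{(s)})\big)^{-1}v.
\]
Index $i$ retires if
\begin{equation}\label{eq:retire}
\Lambda g_i\ge\frac{c_i}{c\,w_i^{(s)}}+\frac1d\sum_{v\in\mv_i}\tau_v.
\end{equation}
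In that case we freeze its weight and its values $\tau_v$, and set $\ell_i\defeq\Tr\mpk_i+d\Lambda g_i$. The weights of the remaining active indices are multiplied by $1+\eta$. Let $w^0\defeq w^{(S+1)}$.

We show by induction that $\mpk(w^{(s)})\preceq\id$. This holds for $s=1$, since $\Tr\mpk(w^{(1)})=\frac14$. If it holds for $s$, then $\mg_s\defeq\mpk(w^{(s+1)}-w^{(s)})\preceq\eta\id$. Every index that is increased violates \eqref{eq:retire}, and $\inprod{\mc(w)}{(\id+\mc(w))^{-1}}\le d$ for all $w\ge0$. Hence
\[
\inprod{\my_s}{\mg_s}\le\eta\sum_{i\text{ increased}}w_i^{(s)}g_i\le\frac\eta\Lambda(1+4)=\frac1{8S}.
\]
Fact~\ref{fact:mmw} with $\xi=1$ and $A=\eta$ now gives $\norm{\mpk(w^{(s+1)})}\le\frac14+\frac28+\eta\ln d\le1$. This proves (a). It also shows that every index retires, since otherwise $w_i^0\Tr\mpk_i>d$ for some $i$.

Item (b) follows from \eqref{eq:retire} and $w^0\ge w^{(s)}$. Inequality \eqref{eq:retire} also gives $c_i/\ell_i\le(c/d)w_i^0$, so (c) follows from (a). Finally $\ell_i\le\inprod{\mpk_i}{\id+2d\Lambda\sum_s\my_s}$, so (d) holds with $D\defeq d+2d\Lambda S=O(d\theta^3)$.

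It remains to compute the estimates. The exponent $\mx$ defining $\my_s$ satisfies $\mzero\preceq\mx\preceq\id/\eta$. So a Taylor polynomial $f$ of degree $O(\theta)$ has $f(\mx)$ within a factor $1\pm0.01$ of $\exp(\mx/2)$. For a sketch $\mq$ with $O(\theta)$ rows, we form $\mq f(\mx)$ in time $\tO(N+d)$. The ratio $\fro{\mq f(\mx)\mmu_i}^2/\fro{\mq f(\mx)}^2$, multiplied by a suitable constant, is a valid $g_i$. Next, approximate $\id+\mc(w^{(s)})$ by $\mr\mr^\top$ using Fact~\ref{fact:ose} and a Cholesky factorization, and form $\mq\mr^{-1}$. A constant multiple of $\norm{\mq\mr^{-1}v}^2$ is a valid $\tau_v$.
\end{proof}

\paragraph{Atoms.} Add a null constraint with $\mpk_0=\mc_0=\mzero$ and $\ell_0=1$. To \emph{draw a packing atom from $i$}, return $u/\norm u$ with probability $\norm u^2/\ell_i$ for each $u\in\mmu_i$, and return $0$ with the remaining probability. To \emph{draw a covering atom from $i$}, return $v/\sqrt{\tau_v}$ with probability $\tau_v/\ell_i$ for each $v\in\mv_i$, and return $0$ otherwise. By (b), these are valid distributions. Let $\cU$ and $\cV$ be the sets of all packing and covering atoms, each of size at most $N+1$. Atoms $u,v$ drawn from $i$ satisfy
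\begin{equation}\label{eq:atoms}
\E[uu^\top]=\mpk_i/\ell_i,\qquad\E[vv^\top]=\mc_i/\ell_i,\qquad\norm u\le1,\qquad v^\top\mh^{-1}v\le1.
\end{equation}

\paragraph{Parameters.} For $0\le j\le L$ and a large enough constant $C$, define
\[
r\defeq\big\lceil(D/\eps^2)^{1/L}\big\rceil,\qquad k_j\defeq r^{L-j},\qquad m_j\defeq\lceil Ck_j\theta/\eps^2\rceil,
\]
\[
\gamma\defeq\frac{k_0}{\eps^2D},\qquad J\defeq\lceil\theta^L/\eps^4\rceil,\qquad T\defeq Jk_0,\qquad\Delta\defeq\frac{\eps T}D=\eps^3J\gamma.
\]
Then $D/\eps^2\le k_0\le2^LD/\eps^2$. So $r=\tO(d^\delta)$ and $T=\tO(d)$, while $\gamma$, $J$ and $\Delta$ are $\tO(1)$. The quantity $\Delta$ will absorb all additive errors, because $\gamma\ge\eps^{-4}$ gives
\begin{equation}\label{eq:delta}
\Delta\ge\max\left\{\gamma\theta/\eps,\ \theta^L/\eps,\ J/\eps\right\}.
\end{equation}
A matrix product in which two dimensions are $\tO(k_j)$ and the third is $\tO(d)$ costs $\tO(dk_j^{\omega-1})$, by splitting into square blocks. For $j<L$, performing $\tO(d/k_{j+1})$ such products costs
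\begin{equation}\label{eq:levelcost}
\tO\big(rd^2k_j^{\omega-2}\big)=\tO\big(d^{\omega+\delta}\big).
\end{equation}

\section{A fast learner for the covering constraint}\label{sec:cover}

In this section we consider the following game. In round $t\in[T]$, a learner outputs $\mb_t$ with $d$ columns and $\tO(1)$ rows, which represents $\my_t\defeq\mb_t^\top\mb_t$. An adversary, who may know all random choices made so far, then reveals an atom $v_t\in\cV$.

\begin{proposition}\label{prop:cover}
There is a learner with total runtime $\tO(N+d^{\omega+\delta})$ such that, with high probability, the following hold for some $G\in[0,J\gamma]$.
\begin{enumerate}[(C1)]
\item $v^\top\my_tv\le2\gamma$ for all $t$ and all $v\in\cV$.
\item $\sum_tv_t^\top\my_tv_t\le(1+O(\eps))G$.
\item $\frac1D\sum_t\Tr\my_t\ge(1-O(\eps))\frac TD-O(\eps)G$.
\item $\lmin\big(\sum_tv_tv_t^\top+\frac{2J}\eps\mc(w^0)\big)\ge(1-2\eps)G-\Delta$.
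\end{enumerate}
\end{proposition}

We develop the necessary properties of ridge regression in Section~\ref{ssec:ridge}, describe the learner in Section~\ref{ssec:learner}, and analyze it in Section~\ref{ssec:coverproof}.

\subsection{Ridge values and their sketches}\label{ssec:ridge}

For matrices $\mm,\mb$ with $d$ columns, and $\mc=\me\me^\top\in\R^{d\times d}$, define
\begin{align}
\Gamma_{\mm,\mb}(\mc)&\defeq\min_{\mx}\ \fro\mx^2+\fro{(\mb-\mx\mm)\me}^2\label{eq:primal}\\
&=\Tr\Big(\mb\me\big(\id+\me^\top\mm^\top\mm\me\big)^{-1}\me^\top\mb^\top\Big)\label{eq:closed}\\
&=\max_{\mw}\ 2\inprod{\mb\me}{\mw}-\fro\mw^2-\fro{\mm\me\mw^\top}^2.\label{eq:dual}
\end{align}
The equalities follow by solving the two quadratic problems. By \eqref{eq:primal}, $\Gamma_{\mm,\mb}$ is a minimum of nondecreasing affine functions of $\mc$. Hence it is concave and nondecreasing, and $0\le\Gamma_{\mm,\mb}(\mc)\le\Tr(\mb\mc\mb^\top)$.

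\begin{lemma}[Chain rule]\label{lem:chain}
Let $\mr\mr^\top=\id+\mm\mc\mm^\top$ with $\mr$ square, and define
\begin{equation}\label{eq:update}
\mm'\defeq\mr^{-1}\mm,\qquad\mb'\defeq\mb-\mx_\star\mm,\qquad\text{where }\mx_\star\defeq\mb\mc\mm^\top(\mr\mr^\top)^{-1}.
\end{equation}
Then $\Gamma_{\mm,\mb}(\mc+\mc')=\Gamma_{\mm,\mb}(\mc)+\Gamma_{\mm',\mb'}(\mc')$ for all $\mc'\succeq\mzero$, and $\norm{\mm'v}\le\norm{\mm v}$ for all $v$.
\end{lemma}

\begin{proof}
Completing the square, the objective in \eqref{eq:primal} equals $\Gamma_{\mm,\mb}(\mc)+\fro{\mx'}^2$ with $\mx'\defeq(\mx-\mx_\star)\mr$. Moreover $\mb-\mx\mm=\mb'-\mx'\mm'$. Add the term for $\mc'$ and minimize over $\mx'$. The last claim holds because $\mr\mr^\top\succeq\id$.
\end{proof}

The next lemma is deliberately asymmetric. Its upper bound holds for all short sequences of atoms at once, while its lower bound concerns a single matrix of full rank. Let $\mu\defeq\frac{1+\eps}{1-\eps}$.

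\begin{lemma}\label{lem:sketch}
Fix $\mm$, $\mb$, $s>0$ and $j\in[L]$. Let $\mpi,\mpi'$ be independent sketches with $m_j$ rows. With high probability:
\begin{enumerate}[(i)]
\item $\norm{\mpi\mm v}^2\le(1+\eps)\norm{\mm v}^2$ for all $v\in\cV$.
\item $\Gamma_{\mpi\mm,\mpi'\mb}(\me\me^\top)\le\mu\,\Gamma_{\mm,\mb}(\me\me^\top)$ for every $\me$ whose columns are at most $k_j$ atoms of $\cV$.
\item $\Gamma_{\mpi\mm,\mpi'\mb}(s\id)\ge(1-\eps)^2\,\Gamma_{\mm,\mb}(s\id)$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $e^{O(k_j\theta)}$ choices of $\me$ in (ii). By Fact~\ref{fact:jl} and a union bound, for all of them, $\mpi$ preserves squared norms within $1\pm\eps$ on the range of $\mm\me$, and $\mpi'$ does so on the range of $\mb\me$. This gives (i). It also gives
\[
\id+\me^\top\mm^\top\mpi^\top\mpi\mm\me\succeq(1-\eps)\big(\id+\me^\top\mm^\top\mm\me\big),\qquad
\me^\top\mb^\top\mpi'^\top\mpi'\mb\me\preceq(1+\eps)\me^\top\mb^\top\mb\me,
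\]
so (ii) follows from \eqref{eq:closed}.

For (iii), let $\me=\sqrt s\,\id$. By \eqref{eq:closed}, $\Gamma_{\mm,\mpi'\mb}(s\id)=\fro{\mpi'\mf}^2$ for the fixed matrix $\mf\defeq\mb\me(\id+s\mm^\top\mm)^{-1/2}$. With high probability this is at least $(1-\eps)\fro\mf^2=(1-\eps)\Gamma_{\mm,\mb}(s\id)$. Now condition on $\mpi'$, and let $\mw$ attain the maximum in \eqref{eq:dual} for $\Gamma_{\mm,\mpi'\mb}(s\id)$. With high probability $\fro{\mpi\mm\me\mw^\top}^2\le(1+\eps)\fro{\mm\me\mw^\top}^2$. Substituting $\mw/(1+\eps)$ into \eqref{eq:dual} then gives $\Gamma_{\mpi\mm,\mpi'\mb}(s\id)\ge\Gamma_{\mm,\mpi'\mb}(s\id)/(1+\eps)$.
\end{proof}

\subsection{The learner}\label{ssec:learner}

The learner is built on Algorithm~\ref{alg:cover}. A call at level $j$ plays $k_j$ consecutive rounds.

\begin{algorithm}[ht]
\caption{$\Cover(j,\mm,\mb,\mc)$}\label{alg:cover}
\begin{algorithmic}[1]
\IF{$j=L$}
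\STATE Output $\mb_t\gets\mb$ in the current round $t$, receive $v_t$, and set $\mc\gets\mc+v_tv_t^\top$
\ELSE
\FOR{$r$ iterations}
\STATE Compute $\mm',\mb'$ from $\mm,\mb,\mc$ by \eqref{eq:update}
\STATE Draw fresh sketches $\mpi,\mpi'$ with $m_{j+1}$ rows
\STATE Run $\Cover(j+1,\mpi\mm',\mpi'\mb',\mzero)$
\STATE $\mc\gets\mc+\sum_tv_tv_t^\top$, where $t$ ranges over the rounds of that call
\ENDFOR
\ENDIF
\end{algorithmic}
\end{algorithm}

At levels $j\ge1$, the matrix $\mc$ is stored as a list of at most $k_j$ atoms. At level $0$ it is stored explicitly.

The learner first uses Fact~\ref{fact:ose} to compute $\ms$ with $\frac1\eps\mc(w^0)\preceq\ms\preceq\frac2\eps\mc(w^0)$. Since $\gamma\ge1/\eps$, we have $\gamma\id+\ms\succeq\mh/\eps$, and so by \eqref{eq:atoms},
\begin{equation}\label{eq:lev}
v^\top(\gamma\id+\ms)^{-1}v\le\eps\qquad\text{for all }v\in\cV.
\end{equation}
It then runs $J$ epochs of $k_0$ rounds. In epoch $e$, it applies Fact~\ref{fact:exp} to the exponent $-\frac\eps\gamma\sum_{e'<e}\mg_{e'}$ to obtain $\mb^{(e)}$, and runs
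\[
\Cover\big(0,\ \gamma^{-1/2}\id,\ \mb^{(e)},\ \ms\big).
\]
Let $\mc^{(e)}$ be the final value of $\mc$ in this call. The learner sets $\mg_e\defeq\mc^{(e)}(\id+\mc^{(e)}/\gamma)^{-1}$.

\subsection{Putting it all together}\label{ssec:coverproof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Let $s_j\defeq k_j/(\eps D)$. Each pair of sketches is drawn after $\mm',\mb'$ are determined. We may therefore assume that Lemma~\ref{lem:sketch} holds for every pair, with $s=s_{j+1}$ for a pair drawn at level $j$. For a call $X$ at level $j$ with arguments $\mm,\mb$, define its \emph{gain} and its \emph{slope} by
\[
g(X)\defeq\Gamma_{\mm,\mb}(\text{final value of }\mc),\qquad\sigma(X)\defeq\Gamma_{\mm,\mb}(s_j\id)/s_j.
\]
Let $X_e$ be the level-$0$ call of epoch $e$, and let $G\defeq\sum_eg(X_e)$. By \eqref{eq:closed}, the arguments of $X_e$ satisfy
\begin{equation}\label{eq:root}
\Gamma_{\mm,\mb}(\mc)=\inprod{\mb^{(e)\top}\mb^{(e)}}{\mc(\id+\mc/\gamma)^{-1}}\le\gamma\qquad\text{for all }\mc\succeq\mzero.
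\end{equation}
In particular $G\le J\gamma$. Since $s_0/\gamma=\eps$, we also get $\sigma(X_e)=1/(1+\eps)$.

\paragraph{Proof of (C4).} We have $\mzero\preceq\mg_e\preceq\gamma\id$ and $\mg_e\preceq\mc^{(e)}$. By \eqref{eq:root} and Facts~\ref{fact:mmw} and~\ref{fact:exp},
\[
\lmin\Big(\sum_e\mc^{(e)}\Big)\ge\lmin\Big(\sum_e\mg_e\Big)\ge\frac{1-\eps}{1+\eps}G-\frac{\gamma\ln d}\eps.
\]
The claim follows from \eqref{eq:delta} and $\sum_e\mc^{(e)}=J\ms+\sum_tv_tv_t^\top$.

\paragraph{Proof of (C2).} Consider a call $X$ at level $j<L$. By the chain rule, each iteration increases $\Gamma_{\mm,\mb}(\mc)$ by $\Gamma_{\mm',\mb'}(\me\me^\top)$, where $\me$ lists the $k_{j+1}$ atoms received in that iteration. By Lemma~\ref{lem:sketch}(ii), the gain of the child call is at most $\mu$ times this increase. So the gains of the children of $X$ sum to at most $\mu g(X)$. By induction,
\begin{equation}\label{eq:gains}
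\sum_{X\text{ at level }j}g(X)\le\mu^jG\qquad\text{for }0\le j\le L.
\end{equation}
At level $0$, we have $\norm{\mm'v}^2=v^\top(\gamma\id+\mc)^{-1}v\le\eps$ for all $v\in\cV$, by \eqref{eq:lev}. By Lemma~\ref{lem:chain} and Lemma~\ref{lem:sketch}(i), each level increases such a squared norm by a factor of at most $1+\eps$. Hence the arguments $\mm,\mb$ of the level-$L$ call for round $t$ satisfy
\begin{equation}\label{eq:leaf}
v^\top\my_tv=\norm{\mb v}^2=\big(1+\norm{\mm v}^2\big)\Gamma_{\mm,\mb}(vv^\top)\le(1+O(\eps))\,\Gamma_{\mm,\mb}(vv^\top)
\end{equation}
for all $v\in\cV$. Taking $v=v_t$ and using \eqref{eq:gains} with $j=L$ proves (C2).

\paragraph{Proof of (C1).} Fix $t$ and $v\in\cV$. For the level-$j$ call containing round $t$, let $h_j$ be the value of its function $\Gamma_{\mm,\mb}$ at the following matrix: its initial $\mc$, plus $v_{t'}v_{t'}^\top$ for all of its rounds $t'<t$, plus $vv^\top$. At level $j+1$ this matrix involves at most $k_{j+1}$ atoms. So Lemma~\ref{lem:sketch}(ii) and the chain rule give $h_{j+1}\le\mu h_j$. By \eqref{eq:root} we have $h_0\le\gamma$, and then \eqref{eq:leaf} gives $v^\top\my_tv\le(1+O(\eps))\mu^L\gamma\le2\gamma$.

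\paragraph{Proof of (C3).} Consider an iteration of a call $X$ at level $j<L$, with current matrix $\mc$ and child $X'$. Using concavity with $s_{j+1}\le s_j$, then the chain rule, and then monotonicity,
\[
\frac{\Gamma_{\mm',\mb'}(s_{j+1}\id)}{s_{j+1}}\ge\frac{\Gamma_{\mm',\mb'}(s_j\id)}{s_j}=\frac{\Gamma_{\mm,\mb}(\mc+s_j\id)-\Gamma_{\mm,\mb}(\mc)}{s_j}\ge\sigma(X)-\frac{g(X)}{s_j}.
\]
Lemma~\ref{lem:sketch}(iii) therefore gives $\sigma(X')\ge(1-\eps)^2\sigma(X)-g(X)/s_j$. Multiply by $k_{j+1}$ and sum over the $r$ children to get
\[
\sum_{X'}k_{j+1}\sigma(X')\ge(1-\eps)^2k_j\sigma(X)-\eps D\,g(X).
\]
The level-$L$ call for round $t$ has slope at most $\fro{\mb_t}^2=\Tr\my_t$. Applying the last display at every level, and using \eqref{eq:gains}, we obtain
\[
\sum_t\Tr\my_t\ge\frac{(1-\eps)^{2L}}{1+\eps}\,T-\eps D\sum_{j<L}\mu^jG,
\]
which is (C3).

\paragraph{Runtime.} At level $j$, the matrices $\mm$ and $\mb$ have $\tO(k_j)$ rows. An iteration forms $\mm\mc\mm^\top$ and $\mb\mc\mm^\top$, factors one matrix of dimension $\tO(k_j)$, and performs $O(1)$ further products. This costs $\tO(dk_j^{\omega-1})$. There are $T/k_{j+1}$ iterations at level $j$, so \eqref{eq:levelcost} applies. Computing $\ms$ and all $\mg_e$ and $\mb^{(e)}$ costs $\tO(N+d^\omega)$.
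\end{proof}

\section{A fast learner for the packing constraint}\label{sec:pack}

We now treat the analogous game for packing. In round $t$, the learner outputs $\mz_t$ as an explicit product $\mf^\top\mf$, where $\mf$ has $\tO(1)$ rows. The adversary then reveals $u_t\in\cU$. Let $\Psi\defeq\sum_tu_t^\top\mz_tu_t$ be the total price paid.

\begin{proposition}\label{prop:pack}
There is a learner such that, with high probability, its runtime is $\tO((1+\Psi)d^{\omega+\delta})$ and the following hold.
\begin{enumerate}[(P1)]
\item $\Tr\mz_t\le1+O(\eps)$ for all $t$.
\item $\lmax\big(\sum_tu_tu_t^\top\big)\le(1+O(\eps))\Psi+O(\Delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cU^+$ be $\cU$ together with the standard basis of $\R^d$. Set $\mpi_0\defeq\id$, and for $1\le j<L$ draw a single sketch $\mpi_j$ with $m_j$ rows. As in Lemma~\ref{lem:sketch}, with high probability
\begin{equation}\label{eq:rip}
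\tfrac12\norm x^2\le\norm{\mpi_jx}^2\le\tfrac32\norm x^2\quad\text{whenever $x$ is spanned by at most $k_j$ elements of }\cU^+.
\end{equation}
Split the coordinates into $\lceil d/k_j\rceil\le k_0/k_j$ groups of size at most $k_j$. Then \eqref{eq:rip} and Cauchy--Schwarz give $\norm{\mpi_j}^2\le\frac32k_0/k_j$. Define constants
\[
A_L\defeq1,\qquad A_j\defeq16+4A_{j+1}\ln m_j\quad(1\le j<L),
\]
so that $A_1=O(\theta^{L-1})$. Let $\eta_0\defeq\eps/A_1$ and $\alpha_0\defeq1$. For $1\le j<L$, let $\eta_j\defeq1/(2A_{j+1})$ and $\alpha_j\defeq\eps k_j/k_0$.

\paragraph{The learner.} The rounds are divided into nested blocks. The whole game is the only level-$0$ block, and each round is a level-$L$ block. For each $0\le j<L$ we maintain a matrix $\mf_j$, which is recomputed at the start of every level-$(j+1)$ block as follows. Let $\mx_j$ be the sum of $u_tu_t^\top$ over the earlier rounds of the current level-$j$ block, and let $\my^{(j)}\propto\exp(\eta_j\mpi_j\mx_j\mpi_j^\top)$. Obtain $\mb$ from Fact~\ref{fact:exp} for this exponent, draw a fresh sketch $\mq$ with $O(\theta/\eps^2)$ rows, and set $\mf_j\defeq\mq\mb\mpi_j$. With high probability,
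\begin{equation}\label{eq:fj}
\norm{\mf_ju}^2\in(1\pm3\eps)\,u^\top\mpi_j^\top\my^{(j)}\mpi_ju\qquad\text{for all }u\in\cU^+.
\end{equation}
The learner outputs $\mz_t\defeq\sum_{j<L}\alpha_j\mf_j^\top\mf_j$.

For $1\le j<L$, the \emph{charge} of a level-$j$ block is the sum of $\norm{\mf_ju_t}^2$ over its rounds, where each term uses the $\mf_j$ current in that round. The block is closed as soon as it has $k_j$ rounds, or its charge reaches $1$, or its parent block is closed.

\paragraph{Proof of (P1).} Summing \eqref{eq:fj} over the standard basis gives $\fro{\mf_j}^2\le(1+3\eps)\norm{\mpi_j}^2$. Hence $\Tr\mz_t\le(1+3\eps)(1+\frac32L\eps)$.

\paragraph{Proof of (P2).} We claim that for $1\le j\le L$, the sum $\mx$ of $u_tu_t^\top$ over any level-$j$ block has $\norm\mx\le A_j$. This is clear for $j=L$. Let $j<L$, and assume the claim for $j+1$. The block has at most $k_j$ atoms, so \eqref{eq:rip} applies to their span. Thus each of its sub-blocks contributes a matrix of norm at most $2A_{j+1}$ to $\mpi_j\mx\mpi_j^\top$. By \eqref{eq:rip} and \eqref{eq:fj}, a single round adds at most $2$ to the charge, so the final charge is at most $3$. By \eqref{eq:fj} again, the sum of $u_t^\top\mpi_j^\top\my^{(j)}\mpi_ju_t$ over the block is at most $4$. Fact~\ref{fact:mmw} with $\xi=1$ and $A=2A_{j+1}$ gives
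\[
\norm{\mpi_j\mx\mpi_j^\top}\le8+2A_{j+1}\ln m_j.
\]
By \eqref{eq:rip}, $\norm\mx$ is at most twice this, which proves the claim.

Now apply Fact~\ref{fact:mmw} to the level-$1$ blocks, with $\xi=\eps$ and $A=A_1$. Together with \eqref{eq:fj}, it yields
\[
\lmax\Big(\sum_tu_tu_t^\top\Big)\le\frac{1+\eps}{1-3\eps}\sum_t\norm{\mf_0u_t}^2+\frac{A_1\ln d}\eps\le(1+O(\eps))\Psi+O(\theta^L/\eps).
\]
The last term is $O(\Delta)$ by \eqref{eq:delta}.

\paragraph{Runtime.} Let $n_j$ be the number of level-$j$ blocks, so $n_0=1$ and $n_L=T$. For $1\le j<L$, the charges at level $j$ sum to at most $\Psi/\alpha_j$. Counting the three reasons for closing a block gives $n_j\le T/k_j+\Psi/\alpha_j+n_{j-1}$. Hence $n_j=\tO((1+\Psi)d/k_j)$ for all $j$.

The matrix $\mf_j$ is computed $n_{j+1}$ times, at a cost of $\tO(dk_j^{\omega-1})$ each. Here $\mx_0$ is maintained explicitly and updated once per level-$1$ block, while for $j\ge1$ we compute $\mpi_j\mx_j\mpi_j^\top$ from the list of atoms. So \eqref{eq:levelcost} applies with an extra factor $1+\Psi$. Updating the charges costs $\tO(d)$ per round.
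\end{proof}

\section{The mixed packing-covering solver}\label{sec:solver}

In this section we add the player who chooses constraints, and prove the main theorem. For $0\le i\le n$, define the reward and the price of constraint $i$ in round $t$ by
\[
a_{t,i}\defeq\inprod{\mc_i}{\my_t}/\ell_i,\qquad b_{t,i}\defeq\inprod{\mpk_i}{\mz_t}/\ell_i.
\]
By \eqref{eq:atoms}, (C1) and (P1), both lie in $[0,2\gamma]$. These bounds can fail only when a sketch fails, and such a failure is determined at the moment the sketch is drawn. All martingale inequalities below are applied to the process stopped at the first failure.

\subsection{Choosing constraints from Poisson feedback}

Computing all rewards and prices in every round would take time $\tO(Nd)$. We sample them with the following data structure, which is analyzed in Appendix~\ref{app:sampler}.

\begin{lemma}\label{lem:sampler}
Let $\mw_1,\dots,\mw_n$ be matrices with $d$ rows and $d+\nnz(\mw_i)\le c_i$. After $\tO(c)$ preprocessing time, a data structure answers $T$ adaptively chosen queries $\mf\in\R^{\tO(1)\times d}$. Call an answer \emph{ideal} if it consists of fresh independent Poisson variables with means $\nu_i\defeq\fro{\mf\mw_i}^2$ for $i\in[n]$. The interaction can be coupled with an ideal one so that, with high probability, they agree throughout. Until the coupling fails, a query takes expected time $\tO(n+d+\sum_ic_i\nu_i)$.
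\end{lemma}

We use one copy with $\mw_i=\mv_i/\sqrt{2\gamma\ell_i}$ and one with $\mw_i=\mmu_i/\sqrt{2\gamma\ell_i}$, and we analyze the ideal interaction. The solver is Algorithm~\ref{alg:main}.

\begin{algorithm}[ht]
\caption{$\mathsf{MPC}(\{\mmu_i,\mv_i\}_{i\in[n]},\eps)$}\label{alg:main}
\begin{algorithmic}[1]
\STATE Compute $w^0$, $\ell$, $\tau$ and $D$ by Lemma~\ref{lem:normalize}, and initialize both learners and both samplers
\STATE $z_{1,i}\gets1$ for $0\le i\le n$
\FOR{$t=1,\dots,T$}
\STATE $p_t\gets z_t/\norm{z_t}_1$
\STATE Obtain $\my_t$ and $\mz_t$, in factored form, from the learners
\STATE Draw $i_t\sim p_t$, draw atoms $v_t$ and $u_t$ from $i_t$, and give them to the learners
\STATE Draw $x_{t,i}\sim\mathrm{Poisson}(a_{t,i}/2\gamma)$ and $y_{t,i}\sim\mathrm{Poisson}(b_{t,i}/2\gamma)$ for all $i$, using Lemma~\ref{lem:sampler}
\STATE $z_{t+1,i}\gets z_{t,i}(1+\eps)^{x_{t,i}}(1-\eps)^{y_{t,i}}$ for $0\le i\le n$
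\ENDFOR
\RETURN $w\defeq\bar w+\frac{3J}\eps w^0$, where $\bar w_i\defeq\sum_tp_{t,i}/\ell_i$ for $i\in[n]$
\end{algorithmic}
\end{algorithm}

Let $\bar a\defeq\sum_t\inprod{p_t}{a_t}$ and $\bar b\defeq\sum_t\inprod{p_t}{b_t}$.

\begin{lemma}\label{lem:regret}
With high probability, every $0\le i\le n$ satisfies
\begin{equation}\label{eq:regret}
\sum_t\Big(\frac{a_{t,i}}{1+\eps}-\frac{b_{t,i}}{1-\eps}\Big)\le(1+\eps)\bar a-(1-\eps)\bar b+O(\Delta).
\end{equation}
\end{lemma}

\begin{proof}
Write $a'\defeq a/2\gamma$ and $b'\defeq b/2\gamma$, which have entries in $[0,1]$. A Poisson variable $x$ with mean $\nu$ has $\E[s^x]=e^{\nu(s-1)}$. Conditioning on the past and on $\my_t,\mz_t$, and using $e^s\le1+s+s^2$ for $|s|\le1$, we get
\[
\E\left[\frac{\norm{z_{t+1}}_1}{\norm{z_t}_1}\right]=\sum_ip_{t,i}e^{\eps(a'_{t,i}-b'_{t,i})}\le\exp\Big(\eps\inprod{p_t}{(1+\eps)a'_t-(1-\eps)b'_t}\Big).
\]
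Dividing $\norm{z_{t+1}}_1$ by the product of these bounds gives a nonnegative supermartingale that starts at $n+1$. By Markov's inequality, with high probability
\[
\ln\norm{z_{T+1}}_1\le\frac\eps{2\gamma}\big((1+\eps)\bar a-(1-\eps)\bar b\big)+O(\theta).
\]
Similarly, $\E[z_{t,i}/z_{t+1,i}]=\exp\big(-\frac{\eps a'_{t,i}}{1+\eps}+\frac{\eps b'_{t,i}}{1-\eps}\big)$. So with high probability
\[
\ln z_{T+1,i}\ge\frac\eps{2\gamma}\sum_t\Big(\frac{a_{t,i}}{1+\eps}-\frac{b_{t,i}}{1-\eps}\Big)-O(\theta).
\]
Combine the two bounds using $z_{T+1,i}\le\norm{z_{T+1}}_1$ and $\gamma\theta/\eps\le\Delta$.
\end{proof}

\subsection{Putting it all together}

\begin{lemma}\label{lem:decide}
There is a constant $K$, depending only on $L$, such that the following holds with probability at least $0.9$. Algorithm~\ref{alg:main} runs in time $\tO(N+nd+d^{\omega+\delta})$, and if $\opt\ge1+K\eps$, then its output satisfies
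\[
\lmin(\mc(w))\ge(1-O(\eps))\lmax(\mpk(w))>0.
\]
\end{lemma}

\begin{proof}
We first relate the sampled atoms to the weights. Apply Fact~\ref{fact:chernoff} to the scalars $v_t^\top\my_tv_t$ and $u_t^\top\mz_tu_t$. They lie in $[0,2\gamma]$, and their conditional means sum to $\bar a$ and $\bar b$. Using (C2) and \eqref{eq:delta}, we get
\begin{equation}\label{eq:scalars}
\bar a\le(1+O(\eps))G+O(\Delta),\qquad\Psi\le(1+\eps)\bar b+O(\Delta).
\end{equation}
Next apply Fact~\ref{fact:chernoff} to $\mh^{-1/2}v_tv_t^\top\mh^{-1/2}$ and to $u_tu_t^\top$. By \eqref{eq:atoms}, and since $J\ge\theta/\eps^4$ with $\eps$ small,
\[
\sum_tv_tv_t^\top\preceq(1+\eps)\mc(\bar w)+\frac J\eps\mh,\qquad(1-\eps)\mpk(\bar w)\preceq\sum_tu_tu_t^\top+\frac J\eps\id.
\]
Recall that $\mh=\id+\mc(w^0)$. The first inequality therefore gives
\[
(1+\eps)\mc(w)\succeq\sum_tv_tv_t^\top+\frac{2J}\eps\mc(w^0)-\frac J\eps\id.
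\]
We combine this with (C4). We combine the second inequality with (P2), \eqref{eq:scalars} and $\mpk(w^0)\preceq\id$. Since $J/\eps\le\Delta$, the results are
\begin{equation}\label{eq:output}
\lmin(\mc(w))\ge(1-O(\eps))G-O(\Delta),\qquad\lmax(\mpk(w))\le(1+O(\eps))\bar b+O(\Delta).
\end{equation}

\paragraph{Correctness.} Suppose that $w^\star\ge0$ has $\mpk(w^\star)\preceq\id$ and $\mc(w^\star)\succeq(1+K\eps)\id$. We may assume $K\eps\le1$, so that the constants hidden below do not depend on $K$. By Lemma~\ref{lem:normalize}(d), the numbers $q_i\defeq\ell_iw_i^\star/D$ for $i\in[n]$ sum to at most $1$. Put the remaining mass on $q_0$. By (C3) and (P1),
\begin{align*}
\sum_t\inprod q{a_t}&\ge\frac{1+K\eps}D\sum_t\Tr\my_t\ge\frac TD+(K-O(1))\Delta-O(\eps)G,\\
\sum_t\inprod q{b_t}&\le\frac1D\sum_t\Tr\mz_t\le\frac TD+O(\Delta).
\end{align*}
Average \eqref{eq:regret} over $i\sim q$, and use $\eps T/D=\Delta$ and the bound on $\bar a$ in \eqref{eq:scalars}. This gives
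\[
(1+O(\eps))G\ge(1-\eps)\bar b+(K-O(1))\Delta.
\]
Substituting \eqref{eq:output}, we obtain
\[
(1+O(\eps))\lmin(\mc(w))\ge(1-O(\eps))\lmax(\mpk(w))+(K-O(1))\Delta.
\]
For a large enough constant $K$, the last term is nonnegative. Finally, $\mpk(w)\ne\mzero$ because $w^0$ is positive.

\paragraph{Runtime.} This part makes no assumption on $\opt$. Since $G\le J\gamma$, \eqref{eq:scalars} gives $\bar a=\tO(1)$. Inequality \eqref{eq:regret} for the null constraint then gives $\bar b=\tO(1)$, and hence $\Psi=\tO(1)$. So the normalization and both learners take time $\tO(N+d^{\omega+\delta})$. Lines 4, 6 and 8 take time $\tO(n+d)$ per round, plus time bounded by the Poisson counts, which we charge to the samplers.

It remains to bound the samplers. By Lemma~\ref{lem:normalize}(c) and (P1),
\[
\sum_t\sum_{i\in[n]}c_ib_{t,i}=\sum_t\Big\langle\sum_ic_i\mpk_i/\ell_i,\ \mz_t\Big\rangle\le\frac{2Tc}d=\tO(c).
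\]
By \eqref{eq:regret}, every $i$ satisfies $\sum_ta_{t,i}\le2\sum_tb_{t,i}+\tO(1)$. Therefore $\sum_t\sum_ic_ia_{t,i}=\tO(c)$ as well. By Lemma~\ref{lem:sampler}, with high probability the conditional expected costs of all queries sum to at most some fixed $B=\tO(c+d^2)$. Stop the process just before this sum would exceed $B$. The stopped process has expected cost at most $B$, so its cost exceeds $100B$ with probability at most $0.01$.
\end{proof}

\begin{theorem}\label{thm:main}
Fix $\delta>0$. Given $\{\mmu_i,\mv_i\}_{i\in[n]}$ and $\eps,\beta\in(0,1)$, a randomized algorithm runs in time
\[
\left(N+nd+d^{\omega+\delta}\right)\cdot\left(\frac1\eps\log\frac{2Nd}\beta\right)^{O_\delta(1)}.
\]
With probability at least $1-\beta$, it returns $w\in\R^n_{\ge0}$ with $\mpk(w)\preceq\id$ and $\lmin(\mc(w))\ge(1-\eps)\opt$, together with a $(1\pm\eps)$-approximation of $\opt$.
\end{theorem}

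\begin{proof}
We first note that for any $w\ge0$, the values $\lmax(\mpk(w))$ and $\lmin(\mc(w))$ can be estimated within $1\pm O(\eps)$ in time $\tO(N+d^\omega)$. Apply Fact~\ref{fact:ose}, which also detects whether $\mc(w)$ is singular. Then compute $(\Tr\mx^p)^{1/p}$ by repeated squaring, where $\mx$ is the approximation or its inverse, and $p=\Theta(\theta/\eps)$ is a power of two. Taking medians of independent repetitions makes all such estimates correct with probability at least $1-\beta/2$.

Let $w_i^{\mathrm u}\defeq1/(n\Tr\mpk_i)$. This point is feasible for \eqref{eq:opt}. Every feasible $w$ has $w_i\le d/\Tr\mpk_i=nd\,w_i^{\mathrm u}$. Hence
\[
\lmin(\mc(w^{\mathrm u}))\le\opt\le nd\cdot\lmin(\mc(w^{\mathrm u})).
\]
If $\mc(w^{\mathrm u})$ is singular, then $\opt=0$ and we return $w^{\mathrm u}$. Otherwise we can list $O(\theta/\eps)$ guesses $g$, one of which has $\opt/g\in[1+K\eps,(1+K\eps)(1+\eps)]$.

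For each guess, run Algorithm~\ref{alg:main} on the matrices $\mpk_i$ and $\mc_i/g$ a total of $O(\log(2/\beta))$ times. Abort any run that exceeds the time bound of Lemma~\ref{lem:decide}. With probability at least $1-\beta/2$, some output has $\lmin(\mc(w))/\lmax(\mpk(w))\ge(1-O(\eps))\opt$. Select the output with the largest estimated ratio, and divide it by an upper estimate of $\lmax(\mpk(w))$. Its estimated ratio approximates $\opt$. Rescaling $\eps$ by a constant completes the proof.
\end{proof}

\section{Applications}\label{sec:apps}

We now specialize Theorem~\ref{thm:main}. Let $a_1,\dots,a_n$ denote the rows of a full-rank matrix $\ma\in\R^{n\times d}$, with zero rows removed.

\subsection{Optimal diagonal scalings}

Besides $\kappa$, the paper \cite{JLMST21} considers the average-case measure $\tau(\cdot)\defeq\Tr(\cdot)/\lmin(\cdot)$. This measure governs the runtime of stochastic solvers, and it bounds the regression risk when the noise scales with the row norms.

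\begin{corollary}\label{cor:scaling}
Fix $\delta>0$, and let $f$ be either $\kappa$ or $\tau$. With high probability, a nonnegative diagonal $\mw$ minimizing the following objectives within a factor $1+\eps$ can be computed in the stated time.
\begin{enumerate}[(a)]
\item $f(\ma^\top\mw\ma)$, in time $\tO(nd+d^{\omega+\delta})$.
\item $f(\mw^{1/2}\mk\mw^{1/2})$ for an explicit positive definite $\mk\in\R^{d\times d}$, in time $\tO(d^{\omega+\delta})$.
\item $f(\mw^{1/2}\ma^\top\ma\mw^{1/2})$, in time $\tO(\nnz(\ma)+d^{\omega+\delta})$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), take $\mc_i=a_ia_i^\top$. Take $\mpk_i=a_ia_i^\top$ if $f=\kappa$, and $\mpk_i=\norm{a_i}^2e_1e_1^\top$ if $f=\tau$. In both cases $\lmax(\mpk(w))/\lmin(\mc(w))=f(\ma^\top\mw\ma)$, where $\mw$ has diagonal $w$.

For (b), factor $\mk=\mr\mr^\top$ with $\mr$ square. The matrices $\mw^{1/2}\mk\mw^{1/2}$ and $\mr^\top\mw\mr$ have the same spectrum, so (a) applies to $\mr$.

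For (c), apply (b) to the approximation of $\ma^\top\ma$ from Fact~\ref{fact:ose}. This changes every objective value by a factor of at most $1/(1-\eps)$.
\end{proof}

\subsection{Covering SDPs, experimental design and least squares}

Taking $\mpk_i=\pi_ie_1e_1^\top$ for positive costs $\pi_i$ solves the pure covering problem
\[
\min\big\{\pi^\top w\;:\;w\ge0,\ \mc(w)\succeq\id\big\}
\]
within a factor $1+\eps$, in the time of Theorem~\ref{thm:main}. The case $\pi_i=1$ and $\mc_i=a_ia_i^\top$ is $E$-optimal experimental design, which thus takes time $\tO(nd+d^{\omega+\delta})$.

Finally, we justify the comparison with least squares. Take a single constraint with $\mpk_1=e_1e_1^\top$, and let $\mc_1$ be the Gram matrix of $[\,s\ma\;\;b\,]$ for a vector $b$ and a scalar $s$. As $s\to\infty$, the value $\opt=\lmin(\mc_1)$ tends to $\min_x\norm{\ma x-b}^2$. A width-independent algorithm that estimates $\opt$ therefore also estimates least squares residuals. We know of no method for that task which improves on the $d^\omega$ term.

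\begin{thebibliography}{JLMSST23}
\small

\bibitem[AK16]{AK16} S.~Arora and S.~Kale. A combinatorial, primal-dual approach to semidefinite programs. \emph{J. ACM}, 2016.

\bibitem[ALO16]{ALO16} Z.~Allen-Zhu, Y.~T. Lee and L.~Orecchia. Using optimization to obtain a width-independent, parallel, simpler, and faster positive SDP solver. \emph{SODA}, 2016.

\bibitem[AW01]{AW01} K.~Azoury and M.~Warmuth. Relative loss bounds for on-line density estimation with the exponential family of distributions. \emph{Machine Learning}, 2001.

\bibitem[BDDW08]{BDDW08} R.~Baraniuk, M.~Davenport, R.~DeVore and M.~Wakin. A simple proof of the restricted isometry property for random matrices. \emph{Constructive Approximation}, 2008.

\bibitem[BLL+21]{BLL21} J.~van den Brand, Y.~T. Lee, Y.~P. Liu, T.~Saranurak, A.~Sidford, Z.~Song and D.~Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. \emph{STOC}, 2021.

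\bibitem[CDST19]{CDST19} Y.~Carmon, J.~Duchi, A.~Sidford and K.~Tian. A rank-1 sketch for matrix multiplicative weights. \emph{COLT}, 2019.

\bibitem[CHW12]{CHW12} K.~Clarkson, E.~Hazan and D.~Woodruff. Sublinear optimization for machine learning. \emph{J. ACM}, 2012.

\bibitem[DMY24]{DMY24} M.~Derezi\'nski, C.~Musco and J.~Yang. Faster linear systems and matrix norm approximation via multi-level sketched preconditioning. arXiv:2405.05865.

\bibitem[EM18]{EM18} K.~Elbassioni and K.~Makino. Finding sparse solutions for packing and covering semidefinite programs. arXiv:1809.09698.

\bibitem[FS55]{FS55} G.~Forsythe and E.~Straus. On best conditioned matrices. \emph{Proc. AMS}, 1955.

\bibitem[GK95]{GK95} M.~Grigoriadis and L.~Khachiyan. A sublinear-time randomized approximation algorithm for matrix games. \emph{Operations Research Letters}, 1995.

\bibitem[JLLPT20]{JLLPT20} A.~Jambulapati, Y.~T. Lee, J.~Li, S.~Padmanabhan and K.~Tian. Positive semidefinite programming: mixed, parallel, and width-independent. arXiv:2002.04830.

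\bibitem[JLMSST23]{JLMSST23} A.~Jambulapati, J.~Li, C.~Musco, K.~Shiragur, A.~Sidford and K.~Tian. Structured semidefinite programming for recovering structured preconditioners. arXiv:2310.18265.

\bibitem[JLMST21]{JLMST21} A.~Jambulapati, J.~Li, C.~Musco, A.~Sidford and K.~Tian. Fast and near-optimal diagonal preconditioning. arXiv:2008.01722.

\bibitem[JPW23]{JPW23} S.~Jiang, B.~Peng and O.~Weinstein. The complexity of dynamic least-squares regression. \emph{FOCS}, 2023.

\bibitem[JY11]{JY11} R.~Jain and P.~Yao. A parallel approximation algorithm for positive semidefinite programming. \emph{FOCS}, 2011.

\bibitem[JY12]{JY12} R.~Jain and P.~Yao. A parallel approximation algorithm for mixed packing and covering semidefinite programs. arXiv:1201.6090.

\bibitem[KY14]{KY14} C.~Koufogiannakis and N.~Young. A nearly linear-time PTAS for explicit fractional packing and covering linear programs. \emph{Algorithmica}, 2014.

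\bibitem[LP26]{LP26} Solving linear programs in truly matrix multiplication time. arXiv:2612.24403.

\bibitem[LS17]{LS17} Y.~T. Lee and H.~Sun. An SDP-based algorithm for linear-sized spectral sparsification. \emph{STOC}, 2017.

\bibitem[NN13]{NN13} J.~Nelson and H.~Nguyen. OSNAP: faster numerical linear algebra algorithms via sparser subspace embeddings. \emph{FOCS}, 2013.

\bibitem[Ope26]{Ope26} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026. See also arXiv:2610.28627 and arXiv:2611.04175.

\bibitem[Ovs26]{Ovs26} M.~Ovsiankin. Computation and applications of Euclidean and normed representations of massive data. arXiv:2609.06329.

\bibitem[PTZ16]{PTZ16} R.~Peng, K.~Tangwongsan and P.~Zhang. Faster and simpler width-independent parallel algorithms for positive semidefinite programming. arXiv:1201.5135.

\bibitem[Slu69]{Slu69} A.~van der Sluis. Condition numbers and equilibration of matrices. \emph{Numerische Mathematik}, 1969.

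\bibitem[SZ26]{SZ26} Z.~Song and R.~Zhang. Semidefinite programming faster than $n^{3.5}$. arXiv:2612.33657.

\bibitem[Tro11]{Tro11} J.~Tropp. Freedman's inequality for matrix martingales. \emph{Electronic Communications in Probability}, 2011.

\bibitem[Ver18]{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem[You01]{You01} N.~Young. Sequential and parallel algorithms for mixed packing and covering. \emph{FOCS}, 2001.

\end{thebibliography}

\appendix

\section{Deferred proofs from Section~\ref{sec:prelims}}\label{app:deferred}

We use two scalar inequalities. For $\xi\in(0,1]$, we have $e^\xi-1\le\xi(1+\xi)$ and $1-e^{-\xi}\ge\xi(1-\xi)$. We also use that, by convexity, $e^{s\mx}\preceq\id+(e^s-1)\mx$ for real $s$ and $\mzero\preceq\mx\preceq\id$.

\begin{proof}[Proof of Fact~\ref{fact:mmw}]
Let $s=\pm\xi$. By the Golden--Thompson inequality, adding $\mg_e$ multiplies the potential $\Tr\exp(\frac sA\sum_{e'<e}\mg_{e'})$ by at most $\exp((e^s-1)\inprod{\my_e^\pm}{\mg_e}/A)$. The potential starts at $m$, and it ends at a value of at least $\exp(\lmax(\frac sA\sum_e\mg_e))$. Take logarithms.
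\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:chernoff}]
Scale so that $A=1$. Given the past, $\log\E e^{s\mx_t}\preceq(e^s-1)\overline\mx_t$. By Lieb's concavity theorem, as in \cite[Section~2]{Tro11}, the process $\Tr\exp(s\sum_t\mx_t-(e^s-1)\sum_t\overline\mx_t)$ is a nonnegative supermartingale. It starts at a value of at most $d$. Apply Markov's inequality with $s=\pm\eps$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:exp}]
Let $p=e^{O(\theta)}$ be a power of two that is a large enough multiple of $(1+\norm\mx^2)/\eps$. Compute $(\id+\mx/2p)^p$ by repeated squaring, and normalize it in Frobenius norm. Each eigenvalue $x$ of $\mx$ satisfies $(1+x/2p)^{2p}=e^{x+O(x^2/p)}$, which gives the claimed accuracy.
\end{proof}

\section{Deferred proofs from Section~\ref{sec:solver}}\label{app:sampler}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}]
Build a binary tree of height $h=\lceil\log_2n\rceil$ with leaves $[n]$, and let $\xi\defeq1/(10(h+1))$. Leaf $i$ stores $\mw_i\mq_i^\top$, where the $\mq_i$ are independent sketches with $O(\theta/\xi^2)$ rows. Every other node stores the sum of the matrices of its children. This takes time $\tO(c)$.

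For a query $\mf$ and a node $o$, let $\nu_o$ be the sum of $\nu_i$ over the leaves below $o$. Let $\ms_o$ be the matrix stored at $o$. Call the query \emph{accurate} if $\fro{\mf\ms_o}^2\in(1\pm\xi)\nu_o$ for all nodes $o$. By Fact~\ref{fact:jl}, a query that is independent of the sketches is accurate with high probability. Define
\[
\hat\nu_o\defeq(1+3\xi)^{1+\mathrm{height}(o)}\fro{\mf\ms_o}^2,
\]
which can be computed in time $\tO(d)$. Note that $(1+3\xi)(1-\xi)\ge1+\xi$. So for an accurate query, $\nu_o\le\hat\nu_o\le2\nu_o$, and $\hat\nu_o$ is at least the sum of $\hat\nu_{o'}$ over the children $o'$ of $o$.

To answer the query, place a Poisson number of particles, with mean $\hat\nu_{\mathrm{root}}$, at the root. The particles move independently. A particle at an internal node $o$ moves to the child $o'$ with probability $\hat\nu_{o'}/\hat\nu_o$, and disappears with the remaining probability. When a particle reaches leaf $i$, we compute $\nu_i$ exactly, in time $\tO(c_i)$, and keep the particle with probability $\nu_i/\hat\nu_i$. We return the number of particles kept at each leaf. If any of these probabilities is invalid, we answer arbitrarily.

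For an accurate query, Poisson thinning shows that the counts are independent and have means exactly $\nu_i$. The expected number of particles is at most $2\sum_i\nu_i$, and each takes time $\tO(d)$ to descend. In expectation, at most $2\nu_i$ of them reach leaf $i$. This gives the time bound.

Finally, consider the ideal interaction, which never looks at the sketches. Its $T$ queries are independent of the sketches, so with high probability all of them are accurate. Conditioned on the sketches, the real and ideal answers to an accurate query have the same law. The two interactions can therefore be coupled to agree until the first inaccurate query.
\end{proof}

\end{document}
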